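\documentclass[a4paper,twoside]{amsart}
\usepackage{amssymb}

\title{Small triangulations of products and cubes by two random choices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\weight}{\operatorname{weight}}
\newcommand{\vertices}{\operatorname{vert}}
\newcommand{\conv}{\operatorname{conv}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
Orden and Santos bounded the number of simplices needed to triangulate a
product $P\times Q$ in terms of given triangulations of $Q$ and of
$P\times\Delta^{m-1}$. Applying the bound to a triangulation of
$I^3\times\Delta^2$ found by computer, they triangulated the cube $I^d$ with
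$O(0.816^d\,d!)$ simplices. We give short proofs of both results. The first
follows from uniqueness of barycentric coordinates and a count of
injections. For the second we need no product and no computer. Lifting the
vertices of $I^d$ to independent random heights, with a suitable law, gives
at most $\pi^d\sqrt{d!/(d+1)}$ simplices on average. Thus $0.816$ can be
replaced by any positive constant, and Hadamard's lower bound is sharp up to
a factor exponential in $d$.
\end{abstract}

\maketitle

\section{Introduction}

Simplicial algorithms for fixed points benefit from cutting the cube
$I^d=[0,1]^d$ into few simplices \cite{Todd}, and it is an old problem to
decide how few are enough. In this paper a \emph{triangulation} of a polytope
is always face to face and has no vertices other than those of the polytope.
Its \emph{size} $|T|$ counts the full-dimensional simplices. Write $\phi_d$
for the minimum size in the case of $I^d$. For $d=1,\dots,7$ the values are
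$1,2,5,16,67,308,1493$; see \cite{Hughes-Anderson}.

Ordering the coordinates in all possible ways gives $\phi_d\le d!$, so it is
customary to measure the saving by the \emph{efficiency}
\[
\rho_d=(\phi_d/d!)^{1/d}.
\]
Haiman \cite{Haiman} showed that $\rho_{k+l}^{k+l}\le\rho_k^k\rho_l^l$. Hence
the sequence converges, and its limit is at most $\rho_7\approx0.840$. Orden
and Santos \cite{OS} lowered this to
\begin{equation}
\label{eq.OS}
\lim_{d\to\infty}\rho_d\le\sqrt[3]{44/81}\approx0.8159,
\end{equation}
and asked whether the limit is zero. Their bound is quoted as the best
available in \cite{Bliss-Su,Glazyrin}, and we know of no later improvement
or shorter proof.

The known lower bounds for $\rho_d$ are of order $1/\sqrt d$. Hadamard's
determinant inequality gives $\rho_d\ge(2-o(1))/\sqrt d$. The constant was
raised by Smith \cite{Smith} and then by Glazyrin \cite{Glazyrin}, who proved
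\begin{equation}
\label{eq.Glazyrin}
\phi_d\ge(d+1)^{(d-1)/2}.
\end{equation}

The proof of \eqref{eq.OS} in \cite{OS} has two ingredients. One is a theorem
on products of arbitrary polytopes, which is the main result of that paper.
The other is a particular triangulation of $I^3\times\Delta^2$, obtained from
an integer program with $74\,400$ variables and then described by means of
the Cayley Trick.

Here we simplify the first ingredient and eliminate the second. Sections
\ref{sec.product} and \ref{sec.size} prove the product theorem in a slightly
stronger form. Section \ref{sec.heights}, which can be read independently,
proves an upper bound for $\phi_d$ that implies $\rho_d\le\pi\sqrt{e/d}$.
This gives \eqref{eq.OS} and shows that the limit is zero. To our knowledge
that bound is new. The only fact about triangulations that we import is the
textbook construction of a regular triangulation from generic heights.

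\section{Overview of the method and results}
\label{sec.overview}

We identify a simplex with its set of vertices. A \emph{face} of a
triangulation is any subset of one of its simplices, while $\sigma\in T$
always means that $\sigma$ is full-dimensional. Let
$\Delta^{m-1}=\conv\{e_1,\dots,e_m\}\subset\R^m$, and abbreviate the vertex
$(p,e_i)$ of $P\times\Delta^{m-1}$ to $(p,i)$. The following notions come
from \cite{OS}.

\begin{defi}
\label{def.weight}
Let $\dim P=l\ge1$ and let $T_0$ triangulate $P\times\Delta^{m-1}$. For
$\tau\in T_0$ put $\tau_i=\{p:(p,i)\in\tau\}$ and $t_i=|\tau_i|-1$. Since
$\tau$ is full-dimensional, $t_i\ge0$ and $t_1+\dots+t_m=l$. Set
\[
\weight(\tau)=\frac1{t_1!\cdots t_m!},\qquad
W(T_0)=\sum_{\tau\in T_0}\weight(\tau).
\]
We call $W(T_0)$ the \emph{weighted size} of $T_0$, and $W(T_0)^{1/l}/m$ its
\emph{weighted efficiency}.
\end{defi}

The next two statements contain Theorems 2.2 and 2.3 of \cite{OS}. There the
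first one has $l$ in place of $l-1$ and the extra hypothesis $m\le n$.

\begin{thm}
\label{thm.product}
Let $P$ and $Q$ be polytopes of dimensions $l\ge 1$ and $n-1$, and let $T_0$
and $T_Q$ be any triangulations of $P\times\Delta^{m-1}$ and $Q$. Then
$P\times Q$ has a triangulation of size at most
\[
|T_Q|\,W(T_0)\left(\frac nm+l-1\right)^l.
\]
\end{thm}

\begin{thm}
\label{thm.recursion}
Suppose that some triangulation of $I^l\times\Delta^{m-1}$ has weighted
efficiency $r$. If $\epsilon>0$ and $n\ge lmr/\epsilon$, then
\[
\rho_{n+l-1}^{\,n+l-1}\le\rho_{n-1}^{\,n-1}\,(r+\epsilon)^l.
\]
Moreover, $\lim_{d\to\infty}\rho_d\le r$.
\end{thm}

(For $n=1$, read $\rho_{n-1}^{\,n-1}$ as $1$.) The computer search is
replaced by the following result.

\begin{thm}
\label{thm.cube}
For every $d\ge1$,
\[
\phi_d\le\pi^d\sqrt{\frac{d!}{d+1}}.
\]
\end{thm}

\begin{coro}
\label{coro.limit}
We have $\rho_d\le\pi\sqrt{e/d}$. In particular $\rho_d\to0$, and
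$\phi_d<0.815^d\,d!$ for all $d\ge41$.
\end{coro}

The proofs consist of three steps.

\begin{enumerate}
\item Given an $m$-coloring of the vertices of $Q$, we list the faces of a
triangulation of $P\times Q$. To verify the list, we compute the barycentric
coordinates of an arbitrary point (Section \ref{sec.product}).
\item We choose the coloring at random and bound the expected size by
counting injections (Section \ref{sec.size}).
\item We choose heights for the vertices of $I^d$ at random. The probability
that a given simplex appears is an explicit integral, and Cauchy--Schwarz
bounds the sum of these integrals (Section \ref{sec.heights}).
\end{enumerate}

The triangulation in (1) is the multi-staircase triangulation of Orden and
Santos, and the random coloring in (2) is their idea too. What changes is the
verification. Step (1) takes the place of their intermediate subdivision,
their matching of facets and their compatibility check between cells. Step
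(2) takes the place of their differentiation of a generating function. A
related construction, for unimodular triangulations of fiber products, is
\cite[Theorem 2.13]{HPPS}.

Step (3) also has antecedents. Summing over all candidate facets of a random
polytope goes back to R\'enyi and Sulanke \cite{Renyi-Sulanke}. Lower hulls
of lattice points with independent random heights were studied in dimension
one by Baccelli and Tran \cite{Baccelli-Tran}, who raise the question of
higher dimensions. Our heights follow the reflected Gumbel law, whose link
with exponential families is familiar as the ``Gumbel-max trick''. Finally,
the passage from $d!$ to roughly $\sqrt{d!}$ parallels the square-root laws
for real zeros of random polynomial systems, where the square root of a
covariance determinant is integrated in the same way
\cite{Edelman-Kostlan,Malajovich}. No result from these papers is used.

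\section{Triangulation of $P\times Q$ induced by a coloring of $Q$}
\label{sec.product}

Let $R$ be a polytope, and let $K$ be a family of subsets of $\vertices(R)$
that is closed under taking subsets. A \emph{$K$-representation} of $x\in R$
is a function $\lambda:\vertices(R)\to\R_{\ge0}$ whose support belongs to $K$
and which satisfies $\sum_v\lambda(v)=1$ and $\sum_v\lambda(v)v=x$. If $K$
consists of the faces of a triangulation $T$, every point has exactly one
such representation, given by its barycentric coordinates. We call it the
$T$-representation. The converse also holds.

\begin{lemma}
\label{lemma.criterion}
If every point of $R$ has exactly one $K$-representation, then the
full-dimensional members of $K$ form a triangulation of $R$.
\end{lemma}

\begin{proof}
Each $S\in K$ is affinely independent, since an affine dependence would let
us perturb the uniform representation of its barycenter. If
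$x\in\conv S\cap\conv S'$ with $S,S'\in K$, the unique representation of $x$
is supported in $S\cap S'$. So $\conv S\cap\conv S'=\conv(S\cap S')$. The
simplices cover $R$, and the full-dimensional ones suffice because their
union is closed and dense.
\end{proof}

A \emph{chain} in a product of two totally ordered sets is a subset that is
totally ordered for the componentwise order. The next lemma is the classical
north-west corner rule for transportation problems.

\begin{lemma}
\label{lemma.corner}
Let $A$ and $B$ be finite totally ordered sets, and let
$\alpha:A\to\R_{\ge0}$ and $\beta:B\to\R_{\ge0}$ have the same sum. There is
exactly one $\gamma:A\times B\to\R_{\ge0}$ that has row sums $\alpha$, has
column sums $\beta$, and is supported on a chain.
\end{lemma}

\begin{proof}
We use induction on $|A|+|B|$. If $A$ or $B$ is empty, both sums are zero and
the empty array is the only solution. Otherwise let $a$ and $b$ be the least
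elements. A chain cannot meet both row $a$ and column $b$ outside $(a,b)$.
This forces $\gamma(a,b)=\min\{\alpha(a),\beta(b)\}$. If, say, the minimum is
$\alpha(a)$, the rest of row $a$ must vanish. Delete that row, subtract
$\alpha(a)$ from $\beta(b)$, and apply the induction hypothesis. Adding the
least element $(a,b)$ to a chain leaves it a chain.
\end{proof}

Now take $P,Q,T_0,T_Q$ as in Theorem \ref{thm.product}. Fix total orders on
$\vertices(P)$ and $\vertices(Q)$, and an arbitrary coloring
$c:\vertices(Q)\to\{1,\dots,m\}$. Let $K_c$ be the family of all
$S\subset\vertices(P)\times\vertices(Q)$ such that
\begin{enumerate}
\item[(a)] $\{q:(p,q)\in S\}$ is a face of $T_Q$;
\item[(b)] $\{(p,c(q)):(p,q)\in S\}$ is a face of $T_0$;
\item[(c)] $S_i=\{(p,q)\in S:c(q)=i\}$ is a chain for every color $i$.
\end{enumerate}

\begin{prop}
\label{prop.triangulation}
The full-dimensional members of $K_c$ form a triangulation $T_c$ of
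$P\times Q$.
\end{prop}

\begin{proof}
The family is closed under taking subsets. Fix $(x,y)\in P\times Q$. For
$\gamma:\vertices(P)\times\vertices(Q)\to\R_{\ge0}$ put
\[
\beta(q)=\sum_p\gamma(p,q),\qquad
\alpha(p,i)=\sum_{q:\,c(q)=i}\gamma(p,q).
\]
When $S$ is the support of $\gamma$, the sets in (a) and (b) are the supports
of $\beta$ and $\alpha$. So $\gamma$ is a $K_c$-representation of $(x,y)$ if
and only if
\begin{enumerate}
\item[(a$'$)] $\beta$ is the $T_Q$-representation of $y$;
\item[(b$'$)] $\alpha$ is the $T_0$-representation of $(x,z)$, where
$z=\sum_q\beta(q)e_{c(q)}$;
\item[(c$'$)] on each block $\vertices(P)\times c^{-1}(i)$, the support of
$\gamma$ is a chain.
\end{enumerate}
Exactly one $\beta$ satisfies (a$'$), and then exactly one $\alpha$ satisfies
(b$'$). These prescribe the row and column sums of every block. The
prescriptions are consistent, because
\[
\sum_p\alpha(p,i)=z_i=\sum_{q:\,c(q)=i}\beta(q).
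\]
By Lemma \ref{lemma.corner}, there is exactly one way to fill each block
subject to (c$'$). Now apply Lemma \ref{lemma.criterion}.
\end{proof}

\section{Size of the triangulation of $P\times Q$}
\label{sec.size}

For $\sigma\in T_Q$ let $\sigma_i$ be its set of vertices of color $i$, and
let $k_i=|\sigma_i|$, so that $\sum_ik_i=n$. For $\tau\in T_0$ we keep the
notation $\tau_i$, $t_i$ of Definition \ref{def.weight}. Write
$k^{\overline t}=k(k+1)\cdots(k+t-1)$, with $k^{\overline0}=1$.

\begin{lemma}
\label{lemma.count}
For every coloring $c$,
\[
|T_c|\le\sum_{\sigma\in T_Q}\sum_{\tau\in T_0}
\weight(\tau)\prod_{i=1}^mk_i^{\overline{t_i}}.
\]
\end{lemma}

\begin{proof}
Given $S\in T_c$, choose $\sigma\in T_Q$ and $\tau\in T_0$ containing the sets
in (a) and (b). Then $S_i$ is a chain in the $(t_i+1)\times k_i$ grid
$\tau_i\times\sigma_i$, so $|S_i|\le t_i+k_i$. These bounds add up to
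$l+n=|S|$, so all of them are attained. A $(t+1)\times k$ grid has
$k^{\overline t}/t!$ chains with $t+k$ elements. Indeed, for $k\ge1$ they are
the $\binom{t+k-1}{t}$ monotone paths between opposite corners, and for $k=0$
there is one if $t=0$ and none otherwise. Multiplying over $i$ bounds the
number of $S$ that correspond to the pair $(\sigma,\tau)$.
\end{proof}

\begin{lemma}
\label{lemma.moment}
Color the vertices of $Q$ independently and uniformly. Then, for each
$\sigma\in T_Q$ and $\tau\in T_0$,
\[
\E\prod_{i=1}^mk_i^{\overline{t_i}}\le\left(\frac nm+l-1\right)^l.
\]
\end{lemma}

\begin{proof}
Let $L$ be a set of $l$ elements, $t_i$ of them colored $i$. Enlarge $\sigma$
to a set $\sigma^+$ by adding $t_i-1$ dummy elements of fixed color $i$, for
each $i$ with $t_i\ge1$. The product in the statement is the number of
color-preserving injections $f:L\to\sigma^+$.

For $s\in L$ and $u\in\sigma^+$, let $\theta(s,u)$ be the probability that
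$u$ has the color of $s$. Distinct elements of $\sigma^+$ have independent
colors, so a given injection preserves colors with probability
$\prod_s\theta(s,f(s))$. Summing this product over all maps $f$, injective or
not, bounds the expectation by
\[
\prod_{s\in L}\sum_{u\in\sigma^+}\theta(s,u)
=\prod_{i:\,t_i\ge1}\left(\frac nm+t_i-1\right)^{t_i}
\le\left(\frac nm+l-1\right)^l.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.product}]
By the two lemmas, $\E|T_c|\le|T_Q|\,W(T_0)(n/m+l-1)^l$. Some coloring does
at least as well as the average.
\end{proof}

\section{Triangulation of $I^d$ induced by random heights}
\label{sec.heights}

Let $V=\{0,1\}^d$. We recall the construction of regular triangulations
\cite[Chapter 2]{DRS}. Call $h:V\to\R$ \emph{generic} if it agrees with no
affine function on any affinely dependent subset of $V$. In that case the
lower facets of $\conv\{(v,h(v)):v\in V\}$ project to a triangulation $T_h$
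of $I^d$. A $d$-simplex $\sigma\subset V$ belongs to $T_h$ exactly when the
affine function that equals $h$ on $\sigma$ is smaller than $h$ on
$V\setminus\sigma$.

Choose the heights $h(v)$ independently, with
\[
\Prob\bigl(h(v)>s\bigr)=\exp(-e^s),
\qquad\text{so that the density is }e^s\exp(-e^s).
\]
Non-generic height vectors lie in finitely many hyperplanes, so $h$ is
generic almost surely.

Throughout this section $\sigma$ ranges over the subsets of $V$ with $d+1$
elements. Put $\hat v=(1,v)\in\R^{d+1}$, and let $D(\sigma)$ be the absolute
value of the determinant of the vectors $\hat v$, $v\in\sigma$. For
$p\in(0,1)^d$ let $\mu_p$ be the law on $V$ under which the coordinates are
independent and the $j$-th one equals $1$ with probability $p_j$. Set
\[
M_p(\sigma)=\prod_{v\in\sigma}\mu_p(v),\qquad
G(p)=\prod_{j=1}^dp_j(1-p_j).
\]

\begin{lemma}
\label{lemma.probability}
For every $\sigma$,
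\[
\Prob(\sigma\in T_h)=d!\int_{(0,1)^d}D(\sigma)M_p(\sigma)\,\frac{dp}{G(p)}.
\]
\end{lemma}

\begin{proof}
If $D(\sigma)=0$, both sides vanish. Otherwise parametrize the heights on
$\sigma$ as $h(v)=\langle a,\hat v\rangle$, with
$a=(a_0,\dots,a_d)\in\R^{d+1}$. This linear substitution has Jacobian
$D(\sigma)$. For all $v\in V$ put $w_v=e^{\langle a,\hat v\rangle}$, and let
$Z=\sum_{v\in V}w_v$. A vertex of $\sigma$ contributes the density
$w_ve^{-w_v}$. Any other vertex satisfies $h(v)>\langle a,\hat v\rangle$ with
probability $e^{-w_v}$. By independence,
\[
\Prob(\sigma\in T_h)
=D(\sigma)\int_{\R^{d+1}}e^{-Z}\prod_{v\in\sigma}w_v\;da.
\]
Now change to the variables
\[
Z=e^{a_0}\prod_{j=1}^d(1+e^{a_j})\in(0,\infty),\qquad
p_j=\frac{e^{a_j}}{1+e^{a_j}}\in(0,1)\quad(1\le j\le d).
\]
We have $w_v=Z\mu_p(v)$. The Jacobian matrix is triangular, with
$\partial Z/\partial a_0=Z$ and $\partial p_j/\partial a_j=p_j(1-p_j)$, so
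$da=dZ\,dp/(Z\,G(p))$. The integral over $Z$ is
$\int_0^\infty Z^de^{-Z}\,dZ=d!$, and what remains is the stated formula.
\end{proof}

\begin{lemma}
\label{lemma.determinant}
For every $p\in(0,1)^d$,
\[
\sum_\sigma D(\sigma)M_p(\sigma)\le\sqrt{\frac{G(p)}{(d+1)!}}.
\]
\end{lemma}

\begin{proof}
Expanding $1=\bigl(\sum_v\mu_p(v)\bigr)^{d+1}$ gives
$\sum_\sigma M_p(\sigma)\le1/(d+1)!$. On the other hand, the Cauchy--Binet
formula gives
\begin{equation}
\label{eq.Binet}
\sum_\sigma D(\sigma)^2M_p(\sigma)
=\det\Bigl(\sum_{v\in V}\mu_p(v)\,\hat v\hat v^{\mathsf T}\Bigr)=G(p).
\end{equation}
For the last equality, replace each $\hat v$ by $(1,v-p)$. This is a linear
map of determinant $1$. Under $\mu_p$ the coordinates of $v-p$ are
independent with mean zero, so the matrix becomes diagonal, with entries
$1,p_1(1-p_1),\dots,p_d(1-p_d)$. The lemma follows from the Cauchy--Schwarz
inequality
$\bigl(\sum DM_p\bigr)^2\le\bigl(\sum M_p\bigr)\bigl(\sum D^2M_p\bigr)$.
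\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cube}]
Sum Lemma \ref{lemma.probability} over $\sigma$ and apply Lemma
\ref{lemma.determinant}:
\[
\phi_d\le\E|T_h|
\le\frac{d!}{\sqrt{(d+1)!}}
\left(\int_0^1\frac{dt}{\sqrt{t(1-t)}}\right)^d
=\pi^d\sqrt{\frac{d!}{d+1}}.\qedhere
\]
\end{proof}

\begin{remark}
Lemma \ref{lemma.probability} and \eqref{eq.Binet} give
$\sum_\sigma D(\sigma)\,\Prob(\sigma\in T_h)=d!$. This is as it should be,
since $\sigma$ has volume $D(\sigma)/d!$ and the cube has volume $1$. So the
volume is governed by the second moment of $D$ and the number of simplices by
the first moment, which explains the square root.
\end{remark}

\section{Consequences for $\rho_d$}
\label{sec.rho}

\begin{proof}[Proof of Corollary \ref{coro.limit}]
By Theorem \ref{thm.cube} and the inequality $d!\ge(d/e)^d$,
\[
\rho_d^d\le\frac{\pi^d}{\sqrt{(d+1)!}}\le\left(\pi\sqrt{e/d}\right)^d.
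\]
Finally, $\pi\sqrt{e/41}<0.81$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.recursion}]
The given triangulation has weighted size $(mr)^l$. Theorem
\ref{thm.product}, with $P=I^l$ and $Q=I^{n-1}$, yields
\[
\phi_{n+l-1}\le\phi_{n-1}(mr)^l\left(\frac nm+l\right)^l
=\phi_{n-1}\,n^l\left(r+\frac{lmr}n\right)^l
\le\phi_{n-1}\,n^l(r+\epsilon)^l.
\]
Dividing by $(n+l-1)!\ge(n-1)!\,n^l$ proves the first assertion. The second
holds because the limit is $0$, by Corollary \ref{coro.limit}.
\end{proof}

The exact optimal weighted efficiencies that \cite{OS} determines for small
$l$ are not needed for these proofs, and we have not rederived them.
Combining Corollary \ref{coro.limit} with Glazyrin's bound
\eqref{eq.Glazyrin} and Stirling's formula, we obtain
\[
e\le\liminf_{d\to\infty}\sqrt d\,\rho_d
\le\limsup_{d\to\infty}\sqrt d\,\rho_d\le\pi\sqrt e.
\]
Thus $\rho_d$ has order exactly $1/\sqrt d$. The two constants differ by the
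factor $\pi/\sqrt e<1.91$, and we do not know whether $\sqrt d\,\rho_d$
converges.

\end{document}
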